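\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{defi}{Definition}[subsection]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Abelian Sandpile Model on the Sierpi\'nski Gasket:\\ the Critical Exponent for Avalanches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Sierpi\'nski gasket has been a test case for the Abelian sandpile model since the nineties. Simulations and scaling arguments predicted that the mass of avalanches obeys a power law, with a critical exponent between $1.46$ and $1.54$. We prove that the tail of the mass does obey a power law, and that the exponent is a different one. If a chip is added on a uniformly chosen vertex in the stationary state, then at least $M$ vertices are fired with probability comparable to $M^{1-\delta}$, where
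$$\delta=2-\frac{\log\big((20+\sqrt{205})/15\big)}{\log 3}\approx 1.2467 .$$
The estimate holds up to constant factors, in finite volume and in the random weak limit. We also compute the exponent for the diameter. The main step is to show that the waves of an avalanche rarely change the large-scale structure of the associated spanning forest.
\end{abstract}

\noindent\emph{\textbf{keywords:}} Abelian sandpile model, critical exponent, avalanche, Sierpi\'nski gasket, uniform spanning tree, random weak limit.

\noindent\emph{\textbf{Mathematics Subject Classification:}} Primary: 60K35; Secondary: 82C22, 28A80.

\section{Introduction}

In the \emph{Abelian Sandpile Model} (ASM) of Bak, Tang and Wiesenfeld \cite{BTW} and Dhar \cite{Dhar}, a vertex holding at least as many chips as its degree is fired, sending one chip to each neighbour. Adding a chip to a stationary configuration triggers an \textbf{avalanche}, whose \textbf{mass} is the number of distinct vertices fired. A central problem is to prove that the mass obeys a power law and to find its \textbf{critical exponent} $\delta$. Here this means that the mass is at least $M$ with probability of order $M^{1-\delta}$.

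The mean-field value $\delta=3/2$ is established for regular trees \cite{DM} and for $\ZZ^d$, $d\geq5$ \cite{Hut}, and up to logarithms for $\ZZ^4$ \cite{HS}. Exponents for $\ZZ^3$ were announced in \cite{LLS}, and a hierarchical lattice is treated in \cite{CCC}. Recurrent graphs are harder, because an avalanche consists of many strongly dependent \emph{waves}, and only the law of a single wave is explicit. On $\ZZ^2$, polynomial lower bounds are proved in \cite{BHJ}, and Bou-Rabee \cite{BR} recently showed that avalanches are finite, with a logarithmic tail bound. Matter and Nagnibeda \cite{MN} computed the decay of avalanches on recurrent Schreier graphs of self-similar groups. Their graphs are cacti, and their method depends on cut vertices.

The Sierpi\'nski gasket is a self-similar graph without cut vertices, and it is one of the examples listed in \cite{MN} for which only simulations are available. These gave the exponents $1.51\pm0.04$ \cite{KU} and $1.46\pm0.05$ \cite{DV}, and Daerden and Vanderzande \cite{DV} conjectured the value $\log(27/5)/\log3\approx1.535$. Heizmann, Kaiser and Sava-Huss \cite{HKS} list both the finiteness of avalanches and the power law as open questions. Put
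$$\lambda=\frac{20+\sqrt{205}}{15}\approx2.2879,\qquad \gamma=\frac{\log(3/\lambda)}{\log3}\approx0.2467 .$$
We prove (Theorem \ref{Main} and Corollary \ref{Limit}) that, when the chip is added on a uniformly chosen vertex,
$$\PP(\text{mass}\geq M)\asymp M^{-\gamma},\qquad \PP(\text{diameter}\geq r)\asymp r^{-\gamma\log3/\log2}.$$
Thus $\delta=1+\gamma$, and none of the predicted values describes the tail. To our knowledge this is the first determination of $\delta$ on a recurrent, one-ended graph without cut vertices. We make no claim about the probability of an individual value of the mass. For a fixed typical root we prove only the upper bound, up to logarithms.

The number $\lambda$ is the growth rate of loop-erased random walk on the gasket \cite{DD,HM,STW}. The lower bound is the easy half: it follows from the description of the last wave in \cite{DMa,IKP,BHJ}. For the upper bound we must show that all the other waves together contribute no more. We first prove that a comparatively small current of chips through a cell of the gasket changes its amount of sand a lot. This is done by adding up local influences, in the spirit of Aizenman and Wehr \cite{AW}, and uses the arithmetic of harmonic functions on the gasket. It yields an observable which changes very slowly from wave to wave, and yet is correlated with the orientation of the spanning forest. Sums of such observables recognize the forest at large scales, so that an avalanche rarely alters it. We burn configurations in stages, as J\'arai and Werning do \cite{JW}. The comparison of waves with spanning trees in Lemma \ref{WaveTree} is close to the joining argument of \cite{BR}.

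The paper is organized as follows. Section \ref{ASM} recalls the model, and Section \ref{Gasket} the spanning forests of the gasket. Section \ref{Cells} describes recurrent configurations cell by cell. The slow observable is constructed in Section \ref{Fluct} and used in Section \ref{Recog} to recognize the forest. The exponent is computed in Section \ref{Aval}. We write $f\lesssim g$ for $f=O(g)$, and $\kappa$ denotes a positive constant which may change from line to line.

\section{Abelian Sandpile Model}\label{ASM}

\subsection{Recurrent configurations}

The facts recalled here can be found in \cite{Jar}. Let $H=(V,E)$ be a finite connected graph with a non-empty set $P$ of \textbf{dissipative} vertices, and let $\Delta u(x)=\sum_{y\sim x}(u(x)-u(y))$. A \textbf{configuration} is a function $\zeta:V\setminus P\to\ZZ$, and we put $|\zeta|=\sum_x\zeta(x)$. It is \textbf{stable} if $\zeta<\deg$ everywhere. A non-empty set $A\subset V\setminus P$ is \textbf{forbidden} if $\zeta(x)<\deg_A(x)$ for all $x\in A$. A stable configuration without forbidden sets is \textbf{recurrent}. The stationary measure is uniform on the recurrent configurations, which are as many as the spanning forests rooted at $P$.

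For every $\zeta$ and every $v:P\to\ZZ$ there is a unique $u:V\to\ZZ$ with $u|_P=v$ such that $\zeta-\Delta u$ is recurrent. We call $u$ the \textbf{odometer} of $(\zeta,v)$ and write $\zeta\oplus v=\zeta-\Delta u$. The maps $\eta\mapsto(\eta+\zeta)\oplus v$ are commuting permutations of the recurrent configurations.

Let $\eta$ be recurrent and $B\subset P$. Burn $B$, and then burn repeatedly any non-dissipative vertex $x$ having at least $\deg(x)-\eta(x)$ burnt neighbours. The resulting set is the \textbf{fire from $B$}. Its indicator function is the odometer of $(\eta,\one_B)$.

We will need the following form of the least action principle (compare \cite{FLP}).

\begin{lem}\label{Compare}
Let $u,u':V\to\ZZ$ agree on $P$. If $\zeta-\Delta u$ is stable and $\zeta-\Delta u'$ has no forbidden set, then $u'\leq u$.
\end{lem}

\begin{proof}
Otherwise let $A$ be the set where $u'-u$ is maximal. On $A$ we have $\Delta(u'-u)\geq\deg-\deg_A$, so $A$ is forbidden for $\zeta-\Delta u'$.
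\end{proof}

\subsection{Waves}

Add a chip on $o\notin P$ to a recurrent configuration $\eta$. While $o$ is unstable, fire it once and stabilize the other vertices. The set $W$ fired in one such round is a \textbf{wave}. Let $\Xi$ be the set of recurrent configurations for the dissipative set $P\cup\{o\}$. Before each wave, the configuration off $o$ is some $\xi\in\Xi$. The wave $W=W(\xi)$ is the fire from $o$, and it leaves $\xi\oplus\one_o$. Let $\mathfrak m$ be the counting measure on $\Xi$, divided by the number of recurrent configurations for $P$.

\begin{lem}[\cite{IKP,BHJ}]\label{Waves}
Every $\xi\in\Xi$ precedes exactly one wave of exactly one avalanche. This wave is the last one if and only if $W(\xi)$ misses a neighbour of $o$.
\end{lem}

Hence the expectation of a sum over the waves of an avalanche is an integral with respect to $\mathfrak m$.

\section{The Sierpi\'nski Gasket and its Spanning Forests}\label{Gasket}

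\subsection{Cells and harmonic functions}

The graph $\Gamma_0$ is a triangle with \textbf{corners} $1,2,3$. The graph $\Gamma_{n+1}$ consists of three copies of $\Gamma_n$, its \textbf{children}, where corner $j$ of child $i$ is identified with corner $i$ of child $j$. Its $i$-th corner is corner $i$ of child $i$. The copies of $\Gamma_k$ arising in this construction are the \textbf{cells of level $k$}; in $\Gamma_n$ they have \textbf{depth} $n-k$. The letters $a,b,c$ denote the corners of a cell in any order. The other vertices form its \textbf{interior}.

Put $R_n=(5/3)^n$. We use the following standard facts \cite{Kig}. Seen from its corners, $\Gamma_n$ is electrically a triangle with resistances $R_n$, and the effective resistance between any two of its vertices is $\lesssim R_n$. If $h$ is harmonic in the interior, its value at the midpoint of $ab$ is $(2h(a)+2h(b)+h(c))/5$. By the scaling of energy and the Cauchy--Schwarz inequality, the sums over the cells $D$ of depth $k$ satisfy
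\begin{equation}\label{energy}
\sum_D(\osc_Dh)^2\lesssim(3/5)^k(\osc h)^2,\qquad\sum_D\osc_Dh\lesssim(9/5)^{k/2}\osc h .
\end{equation}
Let $h_p$ be the harmonic function with corner values $\one_p$. Note that $5^nh_p$ is integer-valued.

\subsection{Types}

Consider a rooted spanning forest of a graph containing a cell $D$, with no root interior to $D$. A corner is \textbf{passive in $D$} if the edge to its parent lies in $D$, and is a \textbf{root of $D$} otherwise. The \textbf{type} of $D$ is:
\begin{itemize}
\item $T_a$, if $a$ is its only root;
\item $S_{ab}$, if $a$ and $c$ are roots, and $b$ is passive and joined to $a$ inside $D$;
\item $O$, if all three corners are roots.
\end{itemize}
An \textbf{arrow} of the type is a pair $(q,p)$, where $p$ is passive and $q$ is the root joined to $p$. The \textbf{trunk} of $D$ is the union of the forest paths realizing the arrows. The \textbf{unrooted type} records only which corners are joined.

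By Kirchhoff's formula, the numbers of forests of $\Gamma_n$ of one given type satisfy
\begin{equation}\label{counts}
N^T_n:N^S_n:N^O_n=3:R_n:R_n^2 .
\end{equation}
In a uniform forest, disjoint cells are independent given their types. The type of a cell fixes the total number of components of its children. Hence the law of their types does not depend on the level, and is computed with the weights $3,1,1$ (see also \cite{STW}).

Let $x,y,z$ be the midpoints of $ab,ac,bc$. We list the children at $a,b,c$ in this order, denoting a child of type $S$ by its joined pair.
\begin{itemize}
\item Type $T$: each of $(ax,T,T)$, $(ay,T,T)$, $(T,bx,T)$, $(T,bz,T)$, $(T,T,cy)$, $(T,T,cz)$ has probability $1/6$.
\item Type $S$, with $a,b$ joined: $(T,T,O)$ has probability $3/10$, and each of $(ax,bx,T)$, $(ax,T,cy)$, $(T,bx,cz)$, $(ax,T,yz)$, $(T,bx,yz)$, $(ay,T,yz)$, $(T,bz,yz)$ has probability $1/10$.
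\item Type $O$: we only need that $(T,bz,O)$ has positive probability.
\end{itemize}
In particular, the child at a given corner is always of type $T$ with positive probability. If that corner is passive, it is also of type $S$ with positive probability.

For the types $T$ and $S$, the expected numbers of children of types $T$ and $S$ crossed by the path from $a$ to $b$ form the matrix $\left(\begin{smallmatrix}5/3&2/3\\6/5&1\end{smallmatrix}\right)$. Its leading eigenvalue is $\lambda$, and we recover:

\begin{lem}[\cite{DD,HM,STW}]\label{Trunk}
In a cell of type $T$ or $S$, the expected number of cells of depth $k$ crossed by the path between two joined corners is $\asymp\lambda^k$.
\end{lem}

\subsection{Rigidity}

A \textbf{walk at depth $k$} in a cell is a sequence of steps, each going from one corner to another corner $p$ of some cell $D$ of depth $k$. The step is \textbf{wrong} if $p$ is a root of $D$. The cell is \textbf{$(k,w)$-rigid} if the following holds: whenever a walk at depth $k$ with at most $w$ wrong steps goes from its corner $q$ to its corner $p\neq q$, the pair $(q,p)$ is an arrow of its type.

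\begin{lem}\label{Rigid}
If $w\leq\kappa k$, then a uniform forest of any given type fails to be $(k,w)$-rigid with probability $\lesssim e^{-\kappa k}$.
\end{lem}

\begin{proof}
There are two kinds of failures: (i) $p$ is a root or $q$ is passive; (ii) the type is $S_{ab}$ and $(q,p)=(c,b)$. Let $A_k$ and $B_k$ be their largest probabilities over the types.

Let $p$ be a root and let $D_l$, $1\leq l\leq k$, be the cell of depth $l$ at $p$. If $D_l$ is of type $T$, its two other corners are passive in $D_l$, so the step by which a walk first arrives in $D_l$ is wrong. Now let $q$ be passive and let $D_l$ be the cell at $q$. If $D_l$ is of type $S$, its two other corners are roots of $D_l$, so the step by which a walk from $q$ first reaches one of them is wrong. In both cases the number of such $l$ dominates a binomial variable with parameters $k,\kappa$. Hence $A_k\lesssim e^{-\kappa k}$ when $w/k$ is small.

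Suppose that (ii) occurs and that no child has a failure of kind (i). Cut the walk into crossings of children. One crossing goes from the component of $c$ to that of $a$. The child crossed must be of type $S$, with its isolated corner in the component of $c$ and its joined pair in that of $a$, and it has a failure of kind (ii). By the list above, the expected number of children in this position is $(2+6)/10$. Thus $B_{i+1}\leq\frac45B_i+3A_i$, and we iterate from $i=\lfloor k/2\rfloor$.
\end{proof}

\section{ASM on Cells}\label{Cells}

\subsection{Firing the corners}

Let $\Omega_n$ be the set of recurrent configurations on $\Gamma_n$ with dissipative corners. The group $\ZZ^3$ acts on it by $\oplus$. Constants and $5^n\ZZ^3$ act trivially, so every \textbf{orbit} has at most $25^n$ elements. If $u$ is the odometer of $(\omega,v)$, let $J_p(\omega,v)=\sum_{x\sim p}(u(x)-u(p))$ be the net number of chips delivered to the corner $p$. By Green's identity,
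\begin{equation}\label{green}
J_p(\omega,v)=\Lambda_p(v)+\langle h_p,\omega-\omega\oplus v\rangle,
\end{equation}
where $\Lambda_p$ does not depend on $\omega$.

Suppose that a cell sits in a larger graph, and that chips are added or removed only outside its interior. By uniqueness of odometers, its interior configuration $\omega$ becomes $\omega\oplus v$, where $v$ is the odometer at its corners. In particular \emph{its orbit is conserved}.

For $p\notin B$, let $r_p(B)=J_p(\omega,\one_B)$ be the number of neighbours of $p$ in the fire from $B$. Let $t_a(\omega)$ be the number of ways of assigning heights to $b$ and $c$ so as to get a recurrent configuration on $\Gamma_n$ with the single dissipative vertex $a$.

\begin{defi}
The \textbf{standard laws} on $\Omega_n$ are the laws proportional to the following weights: $t_a$ for the type $T_a$; $1$ for the type $O$; and either $r_b(\{a\})$ or $r_b(\{a,c\})-r_b(\{c\})$ for the type $S_{ab}$. We write $\EE_\tau$ for the expectation under the standard law of type $\tau$, using the first weight for $S_{ab}$.
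\end{defi}

The second weight for $S_{ab}$ is the first one evaluated at $\omega\oplus\one_c$. Since $\sum_\omega r_b(\{a,c\})=2N_n^S$, symmetry shows that both weights sum to $N^S_n$. The other two weights sum to $N^T_n$ and $N^O_n$. By \eqref{counts}, every standard law has density $\lesssim R_n^2$ with respect to the uniform one.

\subsection{Burning cell by cell}

Let $H$ be an edge-disjoint union of \textbf{pieces}, each being a single edge or a cell meeting the rest only at its corners. The corners and the ends of the single edges are the \textbf{nodes}, and we assume that $P$ consists of nodes. The \textbf{pattern} of a forest rooted at $P$ records the type of every cell and the oriented state of every single edge.

\begin{prop}\label{Burn}
Let $P_0\subset P$. One can assign a pattern to each recurrent configuration so that, under the stationary measure:
\begin{enumerate}
\item the pattern is distributed as that of a uniform forest rooted at $P$;
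\item given the pattern, the interior configurations of the cells are independent, each with a standard law of its type;
\item a node has its root in $P_0$ if and only if it lies in the fire from $P_0$;
\item given the pattern, conditioning on the interior of one cell can be realized by changing only this interior and the heights at its corners.
\end{enumerate}
\end{prop}

\begin{proof}
We run the Burning Algorithm \cite{Dhar,MD} in a special order. A node $x$ burns when it has received $\deg(x)-\eta(x)$ \emph{hits}. To \emph{open} a burnt node in a piece means to spread the fire inside this piece from all the nodes opened in it so far. Each edge of the piece from this fire to another node gives that node one hit. A node which burns in this way is declared passive in the piece, and is immediately opened in it.

At first only $P_0$ is burnt. At each step we take the first pair, in a fixed order, of a burnt node and a piece in which it has not been opened, and we open it; it is a root of this piece. When no pair is left, we burn $P\setminus P_0$ and continue. This produces the pattern of a forest and proves \emph{3}.

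The sequence of steps is determined by the pattern. Fix the pattern and the interior configurations. The heights at the nodes produce this pattern exactly when the decisive hit of each node is one of those it receives in the prescribed step. Describe each height by the position of the decisive hit among the hits of that step. These positions are chosen independently in different pieces. A cell of type $T_a$ offers $t_a$ choices. A cell of type $S_{ab}$ offers $r_b(\{a,c\})-r_b(\{c\})$ choices if $c$ is opened before $a$, and $r_b(\{a\})$ otherwise. Any other piece offers one choice. This proves \emph{2}, and summing over the interiors proves \emph{1}. For \emph{4}, keep the interiors and the positions of all other pieces.
\end{proof}

\subsection{Regular orbits}

Put $s=e^{0.551}>\sqrt3$. We call $\omega\in\Omega_n$ \textbf{regular} if each of the three functions $\langle h_p,\cdot\rangle$ varies by at most $s^n$ on its orbit.

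\begin{lem}\label{Regular}
Under any standard law, $\omega$ fails to be regular with probability $\lesssim\exp(-e^{0.002n})$.
\end{lem}

\begin{proof}
The level of a vertex is the largest level of a cell having it as a corner. Order the edges increasingly by the larger of the levels of their ends, and identify the three corners. We use the bijection of Cori and Le Borgne \cite{CLB}. Repeatedly examine the smallest unexamined edge from a burnt vertex to an unburnt vertex $x$. If it is the $(4-\omega(x))$-th edge examined towards $x$, burn $x$ and put the edge in the tree; otherwise reject it. Thus $3-\omega(x)$ edges towards $x$ are rejected.

As long as no edge of a cycle is rejected, its largest edge cannot be examined. It follows that an edge $e$ is rejected if and only if its ends are not connected by tree edges $\leq e$. Let $G$ be the sum, over the edges with the latter property, of the average of $h_p$ at their ends. By \eqref{energy}, $\langle h_p,3-\omega\rangle=G+O((9/5)^{n/2})$.

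The definition of $G$ makes sense for any set of edges. For an edge of level $k<n$ the property depends only on the cell of level $k+1$ containing it, and this cell has at most $12$ edges of level $k$. Hence adding or removing an edge changes $G$ by at most $12(n+1)$. By \cite{PP}, a $1$-Lipschitz function of a uniform spanning tree with $k$ edges deviates from its mean by $t$ with probability at most $2e^{-t^2/8k}$. So, under the uniform law, $\langle h_p,\omega\rangle$ deviates from its mean by $s^n/2$ with probability $\lesssim\exp(-\kappa n^{-2}(s^2/3)^n)$. Since $s^2/3>e^{0.003}$, we can afford the factor $25^nR_n^2$ coming from the orbit and from the density.
\end{proof}

\section{Fluctuations of the Amount of Sand}\label{Fluct}

\subsection{Arithmetic of harmonic functions}

Let $B_iy$ be five times the vector of corner values, on child $i$, of the harmonic function with corner values $y$. Let $A_i$ be the transpose of $B_i$, acting on vectors with sum zero. Thus
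$$B_1y=(5y_1,\;2y_1+2y_2+y_3,\;2y_1+y_2+2y_3),\qquad A_1x=(3x_1,\;x_2-x_1,\;x_3-x_1).$$
Put $d(y)=\min_{z\in\ZZ^3}\osc(y-z)$. The next lemma says that an integer function whose corner values are far from a period is far from harmonic.

\begin{lem}\label{Deficit}
Let $n\geq2$ and let $u:\Gamma_n\to\ZZ$ have corner values $v$ with $d(v/5^n)\geq1/8$. Then, for each corner $p$, the sum of $h_p|\Delta u|$ over the interior is at least $\kappa2^n$.
\end{lem}

\begin{proof}
First, if $\epsilon\leq1/8$ and $d(y)\geq\epsilon$, then $d(B_iy)\geq\epsilon$ for at least two indices $i$. Indeed, in the coordinates $(y_2-y_1,y_3-y_1)$ the matrix of $B_1$ is $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, and its inverse does not increase the oscillation. So $d(B_iy)<\epsilon$ implies $d(y-k_i\one_i/3)<\epsilon$ for an integer $k_i$. For $i\neq j$ we have $d(k_i\one_i/3-k_j\one_j/3)\geq1/3$, unless $3$ divides both $k_i$ and $k_j$.

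Let $\epsilon_n=(2-(2/3)^n)/20$. We show by induction that $d(v/5^n)\geq\epsilon_n$ implies $\sum|\Delta u|\geq\kappa_02^n$, for a small $\kappa_0$. For $n=0$ the hypothesis is never satisfied. Suppose that $\sum|\Delta u|<\kappa_02^n$. The Green function is $\lesssim R_n$, so the corner values of child $i$, divided by $5^{n-1}$, equal $B_i(v/5^n)+O(\kappa_0(2/3)^n)$. Hence two children satisfy the hypothesis at level $n-1$, a contradiction.

At a corner $x$ of a cell of depth two, interior to $\Gamma_n$, we have $h_p(x)\geq\kappa$. By the maximum principle the Green function with pole $x$ is $\lesssim R_nh_p$. If $\sum h_p|\Delta u|$ is a small multiple of $2^n$, the same argument therefore gives four cells of depth two satisfying the hypothesis at level $n-2$. One of them avoids the two corners other than $p$, and $h_p\geq\kappa$ on it. The lemma follows.
\end{proof}

Let $x_0=(1,-1,0)$. For a word $i_1\dots i_k$ put $x_l=A_{i_l}x_{l-1}$. For a constant $K_0$, call the word \textbf{good} if
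$$K_0^{-1}e^{0.544\,l}\leq\|x_l\|_\infty\leq K_0e^{0.546\,l}\qquad\text{for all }l\leq k .$$

\begin{lem}\label{Words}
For a suitable $K_0$, there are at least $\kappa e^{0.949k}$ good words of length $k$.
\end{lem}

\begin{proof}
Up to scaling and permutation, a non-zero vector with sum zero is $(1,-t,t-1)$ with $0\leq t\leq1/2$. The three matrices multiply its norm by $3$, $1+t$ and $3(1-t)$. Choose them with probabilities $(p,1-2p,p)$. The expected logarithm of the factor is at most $\frac15\log\frac{243}{16}<0.545$ for $p=1/5$, and at least $\frac13\log\frac{27}4>0.545$ for $p=1/3$. At every step choose $p\in[1/5,1/3]$ so that it equals $0.545$. The entropy of the step is at least that of $(1/5,3/5,1/5)$, which exceeds $0.95$.

By Azuma's inequality, if $K_0$ is large, then with probability at least $1/2$ the random word is good and has individual probability at most $K_0e^{-0.949k}$.
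\end{proof}

\subsection{Driving a current through a cell}

Attach to each corner $p$ of $\Gamma_n$ a path of $\ell$ edges ending at a dissipative vertex $p'$, where $\ell$ is the integer nearest to $\frac{29}{45}R_n$. The reason for this length will appear in Subsection \ref{Functionals}. In this subsection and the next, $\eta$ is a uniform recurrent configuration on the resulting graph $\widehat\Gamma_n$, and $\one_p$ refers to $p'$.

\begin{prop}\label{Big}
For $n$ large there is a positive integer $t\leq R_ne^{0.555n}$ such that
$$\EE\,\big|\,|\eta|-|\eta\oplus t\one_a|\,\big|\geq e^{0.474n}.$$
\end{prop}

\begin{proof}
Fix a large constant $n_0$ and put $k=n-n_0$. A good word of length $k$ defines cells $Z=Z_0\subset Z_1\subset\dots\subset Z_k=\Gamma_n$, where $Z_{l-1}$ is child $i_l$ of $Z_l$. Distinct words give distinct cells $Z$ of level $n_0$.

\emph{Choice of $t$.} The harmonic function on $\widehat\Gamma_n$ with boundary values $t\one_a$ equals $\mu t\one_a+\mathrm{const}$ on the corners of $\Gamma_n$, where $\mu=R_n/(R_n+3\ell)\asymp1$. Call $Z$ \emph{active} if $\mu t\,x_k(a)/5^n$ is at distance at least $1/5$ from $\ZZ$. The number $\mu\|x_k\|_\infty/5^n$ tends to $0$. Its product with $R_ne^{0.555n}$ tends to infinity, since $0.544+0.555>\log3$. So each $Z$ is active for some $a$ and at least half of the values of $t$. We fix $a$ and $t$ such that the number $N'$ of active cells is at least $\kappa e^{0.949n}$. By symmetry the choice of $a$ does not matter.

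\emph{The odometer on an active cell.} Let $\mathcal G$ be the event that the interiors of $Z$ and of the two other children of each $Z_l$ are regular. By Proposition \ref{Burn} and Lemma \ref{Regular}, $\PP(\mathcal G^c)=o(3^{-n_0})$ as $n_0\to\infty$, uniformly in $n$. Since orbits are conserved, $\mathcal G$ is invariant under $\oplus$ and under adding chips at the corners of $Z$.

Fix a corner $p$ of $Z$. Let $u$ be the odometer of $(\eta+\delta_p,t\one_a)$, and let $v_l$ be its values at the corners of $Z_l$. The Green function of $Z_l$, with pole at a midpoint, is $\lesssim R_{n_0+l}$ and is harmonic inside each of the cells which define $\mathcal G$. These interiors cover $Z_l$ up to $O(l)$ vertices, where $\Delta u$ is bounded. Hence, on $\mathcal G$,
$$\frac{v_{l-1}}{5^{n_0+l-1}}=B_{i_l}\frac{v_l}{5^{n_0+l}}+O\big((s/3)^{n_0+l}\big).$$
Similarly $v_k=\mu t\one_a+\mathrm{const}+O(R_ns^n)$, because a recurrent configuration has at most one empty vertex inside each attached path. Pair these relations with $x_{l-1}$ and $x_k$ respectively, and sum. As $0.546+0.551<\log3$, the errors form a convergent geometric series, and
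$$\langle x_0,v_0\rangle/5^{n_0}=\mu t\,x_k(a)/5^n+O\big((s/3)^{n_0}\big).$$
For $n_0$ large we conclude that $d(v_0/5^{n_0})\geq1/8$ on $\mathcal G$.

\emph{The influence of an active cell.} For any configuration $\zeta$ put $F(\zeta)=|\zeta|-|\zeta\oplus t\one_a|$. Then $F(\zeta)+t$ is the sum of the odometer over the three neighbours of the dissipative vertices.

Apply Proposition \ref{Burn}, the pieces being the cells of level $n_0$ and the attached edges. Let $\omega$ be the interior configuration of $Z$. Let $\omega^+\equiv3$, except when $\omega$ has the second law of a type $S$; in that case lower to $2$ the two neighbours of the isolated corner. In all cases $\omega^+$ has positive conditional probability. Let $\eta^+$ be obtained from $\eta$ by conditioning on $\omega=\omega^+$, as in part \emph{4}.

Let $\zeta$ agree with $\eta$ except at the corners of $Z$. Let $u$ now be the odometer of $(\zeta,t\one_a)$, with values $v$ at these corners. Define $u'$ to be the odometer of $(\omega^+,v)$ inside $Z$, and $u$ elsewhere. Then $\eta^+-\Delta u'$ equals $\omega^+\oplus v$ in the interior of $Z$ and $\zeta-\Delta u$ outside $Z$. By \eqref{green}, at a corner $q$ of $Z$ it is at least
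\begin{equation}\label{corner}
\eta^+(q)-\zeta(q)+\langle h_q,\omega^+-\omega^+\oplus v\rangle-\langle h_q,\omega-\omega\oplus v\rangle .
\end{equation}
If \eqref{corner} is at least $4$ at all three corners, there is no forbidden set, and Lemma \ref{Compare} gives $F(\eta^+)\geq F(\zeta)$. This always holds for $\zeta=\eta-k_0\sum_q\delta_q$, with a suitable $k_0\lesssim3^{n_0}$. On $\mathcal G$ it also holds for $\zeta=\eta+\delta_p$. Indeed, $\omega^+-\omega^+\oplus v$ is non-negative except possibly at two vertices, so by Lemma \ref{Deficit} the expression \eqref{corner} is at least $\kappa2^{n_0}-s^{n_0}-8$.

Adding a chip at a corner of $Z$ and applying $\oplus$ permutes $\mathcal G$ and $\mathcal G^c$. So $F(\eta+\delta_p)-F(\eta)$ has mean $1$ on $\mathcal G$, and $F(\eta-k_0\sum_q\delta_q)-F(\eta)$ has mean $-3k_0$ on $\mathcal G^c$. Therefore, for $n_0$ large,
$$\EE F(\eta^+)-\EE F(\eta)\geq\PP(\mathcal G)-3k_0\PP(\mathcal G^c)\geq1/2 .$$

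\emph{Adding up.} Let $Y$ be the sum, over the active cells, of $\one_{\omega=\omega^+}/\PP(\omega=\omega^+\mid\text{pattern})-1$. We have shown that $\EE[F(\eta)Y]\geq N'/2$. Given the pattern, the summands are independent, centred and bounded. So $|Y|\leq n\sqrt{N'}$ except with probability $2e^{-\kappa n^2}$. As $|F(\eta)|\lesssim3^n$, we obtain $\EE|F(\eta)|\geq\sqrt{N'}/4n\geq e^{0.474n}$.
\end{proof}

\subsection{A slowly varying observable}

\begin{prop}\label{Slow}
For $n$ large there are functions $g_1,g_2,g_3:\Omega_n\to[-1,1]$, permuted by the symmetries of $\Gamma_n$, such that
$$\beta_n:=\tfrac{29}{44}(\EE_{T_a}g_a-\EE_{T_b}g_a)+\tfrac{15}{44}(\EE_{S_{ab}}g_a-\EE_{S_{ba}}g_a)\geq e^{-0.082n}$$
and, for every $\omega$ and every set $B$ of corners,
\begin{equation}\label{slow}
|g_a(\omega\oplus\one_B)-g_a(\omega)|\leq\beta_ne^{-0.473n}\big(R_n^{-1}+\one_{J(\omega,\one_B)\neq0}\big).
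\end{equation}
\end{prop}

\begin{proof}
Let $Q_k$ be the operator averaging a function of $\eta$ over the shifts by $v\in\{0,\dots,2^k-1\}^3$. Write $U(\eta)=|\eta|$, $\nabla U(\eta)=U(\eta\oplus\one_a)-U(\eta)$ and $e_k=\|Q_k\nabla U\|_{L^1}$. Then $\|Q_{k+1}U-Q_kU\|_{L^1}\leq3\cdot2^ke_k$, and the shift by $t\one_a$ changes $Q_kU$ by at most $te_k$ in $L^1$. By Proposition \ref{Big} and telescoping, there is a $k$ with
$$2^k\leq2R_ne^{0.555n}\qquad\text{and}\qquad2^ke_k\gtrsim e^{0.474n}/n .$$

Let $\varphi_{pq}$ be the indicator that the fire from $p'$ contains the neighbour of $q'$. Firing $a',b',c'$ in turn fires every vertex once, so
$$-\nabla U(\eta)=\varphi_{ab}(\eta)+\varphi_{ac}(\eta)-\varphi_{ba}(\eta\oplus\one_a)-\varphi_{ca}(\eta\oplus\one_{\{a,b\}}).$$
Put $I_a=\sum_{q\neq a}(\varphi_{aq}-\varphi_{qa})$. A unit shift changes $Q_k\varphi_{pq}$ by $O(2^{-k})$, hence $2^k\|Q_kI_a\|_{L^1}\gtrsim e^{0.474n}/n$. The function $\hat g_a=Q_k^*\operatorname{sign}(Q_kI_a)$ is bounded by $1$, changes by $O(2^{-k})$ under a unit shift, and satisfies $\EE[\hat g_aI_a]=\|Q_kI_a\|_{L^1}$.

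For $\omega\in\Omega_n$ let $\hat\omega$ be its extension by maximal heights, and put $g_a(\omega)=\hat g_a(\hat\omega)$. A chip at distance $i\leq\ell$ from $p'$ is equivalent to the shift by $i\one_p$, as one sees from the function $(i-\operatorname{dist}(\cdot,p'))_+$. Any recurrent extension of $\omega$ differs from $\hat\omega$ by boundedly many chips, so $\hat g_a=g_a+O(R_n2^{-k})$. For the same reason, the maximal extension of $\omega\oplus\one_B$ is $\hat\omega\oplus(\one_B-\ell J(\omega,\one_B))$. So the left side of \eqref{slow} is
\begin{equation}\label{slow2}
\lesssim R_n2^{-k}\big(R_n^{-1}+\one_{J(\omega,\one_B)\neq0}\big).
\end{equation}

Apply Proposition \ref{Burn} with $\Gamma_n$ as one piece and $P_0=\{a'\}$. The event $\varphi_{ab}=1$ consists of $\ell$ patterns of type $T_a$, one for each edge that may be missing on the path at $c$, and of one pattern of type $S_{ab}$, in which $a$ is opened first. By \eqref{counts}, $\ell N_n^T/N_n^S=29/15+O(R_n^{-1})$ and $\EE\varphi_{ab}\lesssim R_n^{-1}$. By symmetry,
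$$2\beta_n+O(R_n2^{-k}+R_n^{-1})=\frac{\EE[\hat g_aI_a]}{\EE\varphi_{ab}}\gtrsim R_n2^{-k}\,\frac{e^{0.474n}}n\gtrsim\frac{e^{-0.081n}}{n}.$$
The error terms are negligible. This gives the bound on $\beta_n$ and, together with \eqref{slow2}, the bound \eqref{slow}.
\end{proof}

\section{Recognizing the Type of a Cell}\label{Recog}

\subsection{Linear functionals of types}\label{Functionals}

A \textbf{functional} is a function $\Theta(\tau;\chi)$ of a type $\tau$ and of corner values $\chi\in\mathbb R^3$ which is linear in $\chi$, vanishes on constants, and is invariant under the symmetries of the cell. Functionals form a space of dimension three, on which we fix a norm. By symmetry,
$$\Theta(T_a;\chi)-\Theta(T_b;\chi)=\alpha_T(\chi_a-\chi_b),\qquad\Theta(S_{ab};\chi)-\Theta(S_{ba};\chi)=\alpha_S(\chi_a-\chi_b).$$
Let $\mathcal L\Theta(\tau;\chi)$ be the expected sum of $\Theta$ over the children of a cell of type $\tau$, where $\chi$ is extended harmonically.

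\begin{lem}\label{Eigen}
There is a functional $\Psi$ with $\mathcal L\Psi=\Psi$ and $\alpha_T=\alpha_S=1$. For every $\Theta$,
$$\big\|\mathcal L^k\Theta-(\tfrac{29}{44}\alpha_T+\tfrac{15}{44}\alpha_S)\Psi\big\|\lesssim(9/25)^k\|\Theta\| .$$
Moreover, $\Psi(\tau;\one_p)-\one_{p\text{ is a root}}$ depends only on the unrooted type.
\end{lem}

\begin{proof}
Moving the root from $a$ to $b$ changes only the types of the children crossed by the path from $a$ to $b$. Take $\chi=(1,-1,0)$ at $(a,b,c)$, so that $\chi=(0,\frac15,-\frac15)$ at $(x,y,z)$. By the list in Section \ref{Gasket}, the expected drop of $\chi$ along the path within children of type $S$ is $3/5$ for the type $T$ and $21/25$ for the type $S$. The total drop is $2$. Hence $\mathcal L$ acts on $(\alpha_T,\alpha_S)$ by
$$\begin{pmatrix}7/10&3/10\\29/50&21/50\end{pmatrix}.$$
This matrix has eigenvalues $1$ and $3/25$, and stationary vector $(\frac{29}{44},\frac{15}{44})$.

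The functionals with $\alpha_T=\alpha_S=0$ are the multiples of the one which equals $\chi_c-\bar\chi$ on $S_{ab}$ and vanishes on the types $T$ and $O$; here $\bar\chi$ is the average of $\chi$. For $\chi=\one_c$ its value on $S_{ab}$ is $2/3$, and the list gives $6/25$ for its image under $\mathcal L$. So the third eigenvalue is $9/25$. The last assertion restates that $\alpha_T=\alpha_S=1$.
\end{proof}

\subsection{A test for roots}

Consider a cell of large level $j$, and put
$$n=\lfloor3j/4\rfloor,\qquad K=\lfloor j^{3/4}\rfloor,\qquad L=\lfloor j^{7/8}\rfloor,\qquad w=\lfloor j^{1/2}\rfloor .$$
Its subcells of level $n$ are the \textbf{base cells}, and those of depth $K$ are the \textbf{test cells}. Let $p$ be a corner of a test cell $D$, and let $D=D_0\supset D_1\supset\dots$ be the successive subcells at $p$. Let $h^l$ be the function $h_p$ of $D_l$. With $f(\omega;\chi)=\sum_q(\chi_q-\bar\chi)g_q(\omega)$, define
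$$X_{D,p}=\frac1{L\beta_n}\sum_{l=0}^{L-1}\sum_{Z\subset D_l}f(\omega_Z;h^l)-\psi .$$
Here $Z$ runs over base cells, $\omega_Z$ is the interior configuration of $Z$, $h^l$ is evaluated at the corners of $Z$, and $\psi$ is a constant chosen below. We say that $D$ \textbf{errs} if $|X_{D,p}-\one_{p\text{ is a root of }D}|\geq1/4$ for some $p$.

\begin{lem}\label{Test}
Let the types of the base cells be those of a uniform forest of a given type and, given these, let the $\omega_Z$ be independent with standard laws. Then some test cell errs with probability $\lesssim\exp(-\kappa j^{7/8})$, and more than $w$ test cells err with probability $\lesssim\exp(-\kappa j^{11/8})$.
\end{lem}

\begin{proof}
Let $\Phi(\tau;\chi)=\EE_\tau f(\cdot;\chi)$. This is a functional of bounded norm with $\frac{29}{44}\alpha_T+\frac{15}{44}\alpha_S=\beta_n$. Let $X'_{D,p}$ be defined like $X_{D,p}$, with $\Phi(\tau_Z;h^l)$ in place of $f(\omega_Z;h^l)$. The base cells have depth $k=j/4-o(j)$ in each $D_l$, so
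\begin{equation}\label{noise}
\beta_n^{-2}(3/5)^k\lesssim e^{-0.004j}.
\end{equation}

\emph{The configurations.} By \eqref{slow}, the means of $g_q$ under the two laws of a type $S$ differ by $O(\beta_ne^{-0.473n})$. By \eqref{energy}, the mean of $X-X'$ given all the types is therefore $o(1)$. By \eqref{energy}, \eqref{noise} and Hoeffding's inequality, $|X-X'|<1/8$ except with conditional probability $\lesssim e^{-j}$.

\emph{The types.} Condition on the type of $D$, and reveal the types of the children of one cell at a time, from the top down. Write $\Phi=\beta_n\Psi+\Phi'$. By Lemma \ref{Eigen}, the sum $\sum_Z\Phi'(\tau_Z;h^l)$ has mean $O((9/25)^k)$ given the type of $D_l$. Its martingale increment at a cell $D'$ of depth $i$ in $D_l$ is $\lesssim(9/25)^{k-i}\osc_{D'}h^l$. The squares of these bounds add up to $O((3/5)^k)$. By \eqref{noise} and Azuma's inequality, $\Phi'$ contributes less than $1/24$ to $X'$, except with probability $\lesssim e^{-j}$.

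Since $\mathcal L\Psi=\Psi$, the sum $\sum_l\sum_Z\Psi(\tau_Z;h^l)$ equals $\sum_l\Psi(\tau_{D_l};\one_p)$ plus a martingale. For $l'\leq l$, the restriction of $h^{l'}$ to $D_l$ is $(3/5)^{l-l'}h^l+\mathrm{const}$. So the increment at $D'$ is $\lesssim\osc_{D'}h^l$, where $l<L$ is the largest index with $D'\subset D_l$. The squares add up to $O(L)$, and the martingale is smaller than $L/24$ except with probability $\lesssim e^{-\kappa L}$.

Finally, $p$ is a root of every $D_l$ or of none. The unrooted types of the $D_l$ form a finite Markov chain in which every state leads to $T$ in one step. Let $\psi$ be the stationary mean of $\Psi(\tau;\one_p)-\one_{p\text{ is a root}}$. The average of this function over $L$ steps is within $1/24$ of $\psi$, except with probability $\lesssim e^{-\kappa L}$.

Thus an error requires a deviation of the configurations or a deviation of the types, each of probability $\lesssim e^{-\kappa L}$. Deviations of the first kind are independent for different test cells, given all the types. Those of the second kind are independent given the types of the test cells. There are $3^K=e^{o(L)}$ test cells, and more than $w$ errors require more than $w/2$ deviations of one kind. Both bounds follow.
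\end{proof}

\subsection{Clean cells}

For $\omega\in\Omega_j$ and $\theta\in(0,1)$, let $\mathcal A_\theta(\omega)$ be the set of pairs $(q,p)$ of distinct corners with the following property: there is a walk at depth $K$ from $q$ to $p$ in which at most $w$ steps arrive, within a test cell $D$, at a corner $x$ with $X_{D,x}>\theta$. This set depends on $\omega$ alone.

\begin{defi}
A configuration $\omega$ is \textbf{faithful} if $r_p(B)>0$ implies $(q,p)\in\mathcal A_{1/4}(\omega)$ for some $q\in B$. It is \textbf{clean for the type $\tau$} if its whole orbit is faithful and $\mathcal A_{3/4}(\omega)$ consists of arrows of $\tau$.
\end{defi}

\begin{prop}\label{Clean}
Under any standard law on $\Omega_j$, the configuration fails to be clean for its type with probability at most $\varepsilon_j\lesssim\exp(-\kappa j^{3/4})$.
\end{prop}

\begin{proof}
Fix $p$ and $B\not\ni p$. Apply Proposition \ref{Burn} to $\Gamma_j$, cut into base cells, with the two corners other than $p$ dissipative and $P_0=B$. If $r_p(B)>0$, then $\omega$ together with height $1$ at $p$ is recurrent, and $p$ lies in the fire from $B$. The path of the pattern from $B$ to $p$ is a walk without wrong steps which uses each test cell at most once. If $\omega$ violates faithfulness for $(p,B)$, more than $w$ test cells must therefore err. There are $2N_j^S\leq2|\Omega_j|$ recurrent configurations. By Lemma \ref{Test}, the proportion of unfaithful elements of $\Omega_j$ is $\lesssim\exp(-\kappa j^{11/8})$. This bound absorbs the factor $25^jR_j^2$ for the orbit and the density.

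To realize a standard law of type $\tau$, take the roots of $\tau$ as dissipative vertices. For $S_{ab}$, take $P_0=\{a\}$ or $P_0=\{c\}$ and condition on the root of $b$ being $a$. If no test cell errs and the forest is $(K,w)$-rigid, then $\mathcal A_{3/4}(\omega)$ consists of arrows of $\tau$. We conclude by Lemmas \ref{Rigid} and \ref{Test}.
\end{proof}

\section{Avalanches on the Sierpi\'nski Gasket}\label{Aval}

\subsection{The critical exponent}

Let the corners of $\Gamma_N$ be dissipative. Add a chip to a stationary configuration on an independent uniform vertex $o$, and let $Av$ be the set of fired vertices.

\begin{thm}\label{Main}
Uniformly in $N$, $1\leq M\leq3^{N-2}$ and $1\leq r\leq2^{N-2}$,
$$\PP(|Av|\geq M)\asymp M^{-\gamma}\qquad\text{and}\qquad\PP(\operatorname{diam}Av\geq r)\asymp r^{-\gamma\log3/\log2},$$
where the diameter is measured in the metric of $\Gamma_N$. The same estimates hold for the last wave.
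\end{thm}

Up to constant factors, we may take $o$ to be a uniform corner of a uniform cell $C_0$ of level $0$. Let $C_0\subset C_1\subset\dots\subset C_N$ be the cells containing $C_0$. The positions of the $C_j$ within their parents are independent and uniform. The \textbf{$j$-th ring} consists of the two other children of $C_{j+1}$.

Let $j_*$ be such that Section \ref{Recog} applies to all levels $j\geq j_*$. Given a configuration, draw in each ring cell of such a level the arrows $\mathcal A_{3/4}$ of its interior if its orbit is faithful, and all six arrows otherwise. For $j_*\leq i\leq m$, let $\mathcal E_{i,m}$ be the event that the arrows of the rings $i,\dots,m-1$ contain a directed path, possibly empty, from a corner of $C_i$ to a corner of $C_m$.

We compare this with a simpler model. Given a rooted forest, \emph{mark} each ring cell of level $j$ independently with probability $\varepsilon_j$. Draw all six arrows in a marked cell, and the arrows of its type in an unmarked one. Let $\Pi_{i,m}$ be the probability of a path as above; it is a function of the types of the ring cells. Use the ring cells as pieces in Proposition \ref{Burn}. By Proposition \ref{Clean}, both for the stationary measure and for the uniform measure on $\Xi$,
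\begin{equation}\label{domination}
\PP(\mathcal E_{i,m}\mid\text{pattern})\leq\Pi_{i,m}.
\end{equation}
Let $\overline\Pi_{i,m}$ be the mean of $\Pi_{i,m}$ for a uniform forest rooted at the corners of $\Gamma_N$. It still depends on the positions of the $C_j$.

\begin{lem}\label{Spine}
We have $\EE\,\overline\Pi_{i,m}\lesssim(\lambda/3)^{m-i}$.
\end{lem}

\begin{proof}
Let $a_m$ be the probability of a path in the marked model, averaged over the positions and maximized over the type of $C_m$. If the path uses no marked cell, then $C_i$ touches the trunk or a corner of $C_m$. By Lemma \ref{Trunk} this has probability $\lesssim(\lambda/3)^{m-i}$.

Otherwise, let $j$ be the outermost ring in which a marked cell is used. The path first reaches a corner of $C_j$ through the rings below $j$. It ends by going from $C_{j+1}$ to a corner of $C_m$ through unmarked cells. By the independence of disjoint cells given their types,
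$$a_m\lesssim(\lambda/3)^{m-i}+\sum_{j=i}^{m-1}a_j\,\varepsilon_j\,(\lambda/3)^{m-j}.$$
Since $\sum\varepsilon_j<\infty$, the discrete Gronwall inequality gives the result.
\end{proof}

\begin{lem}\label{WaveTree}
Let $x,y\in C_i$, and let $R(x,y)$ be their effective resistance in $C_i$. Then
$$\mathfrak m\big(x\in W,\ y\notin W,\ \mathcal E_{i,m}\big)\lesssim R(x,y)\,\overline\Pi_{i,m}.$$
\end{lem}

\begin{proof}
Cut $C_i$ into cells of level $0$, and apply \eqref{domination} with $P_0=\{o\}$. It suffices to compare two sums of $\Pi_{i,m}$. The first is over the forests with the extra root $o$ in which $x$ is joined to $o$ and $y$ is not. The second is over the forests without the extra root.

Fix the oriented edges outside $C_i$ of a forest of the first kind; they determine $\Pi_{i,m}$. Let $Q$ be the set of corners of $C_i$ which are dissipative or have their parent edge outside $C_i$. Following the path from $y$, we find $q_0\in Q$ whose path to a corner of $\Gamma_N$ does not return to $C_i$. Any forest of $C_i$ rooted at $Q$, in which the other corners are joined to $q_0$, completes the fixed edges to a forest of the second kind. By \eqref{counts} there are $\gtrsim N_i^TR_i^{|Q|-1}$ of them.

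A completion of the first kind is a forest of $C_i$ rooted at $Q\cup\{o\}$ which separates $x$ from $y$. Identifying $x$ with $y$ turns it into a forest rooted at $Q$. By Kirchhoff's formula, the number of those is at most $R(x,y)$ times the number of forests of $C_i$ rooted at $Q$. The latter is $\lesssim N_i^TR_i^{|Q|-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
\emph{Upper bound.} If no corner of $C_m$ is fired, then $Av\subset C_m$. It is therefore enough to show that a corner of $C_m$ is fired with probability $\lesssim(\lambda/3)^m=3^{-\gamma m}$.

For $j\geq j_*$ and $\xi\in\Xi$ put
$$V_j(\xi)=\sum_{D,p}|X_{D,p}(\xi\oplus\one_o)-X_{D,p}(\xi)|,$$
where the sum is over the test cells of the $j$-th ring and their corners. Call this ring \emph{disturbed} if the sum of $V_j$ over the waves of the avalanche exceeds $1/2$.

Suppose that a corner of $C_m$ is fired and that the rings $i,\dots,m-1$ are not disturbed. We claim that $\mathcal E_{i,m}$ holds before \emph{every} wave of the avalanche. Consider a wave containing a corner of $C_m$, up to the moment when the first such corner is fired. Let $p\notin C_i$ be a corner of a ring cell, fired by that moment. It has received a chip from within a ring cell. So $r_p(B)>0$ in that cell, where $B$ is the set of its corners fired before $p$. Either the orbit of the cell is unfaithful, or $(q,p)\in\mathcal A_{1/4}$ for some $q\in B$. In the second case $(q,p)\in\mathcal A_{3/4}$ before every wave, since each $X_{D,x}$ varies by at most $1/2$. Orbits are conserved, so in both cases an arrow from $B$ to $p$ is drawn before every wave. Tracing these arrows back to $C_i$ proves the claim.

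Decompose according to the outermost disturbed ring below $m$, if there is one. Lemma \ref{Waves} gives, for fixed $o$ and $C_0$,
\begin{equation}\label{decomposition}
\PP(\text{a corner of $C_m$ is fired})\leq\overline\Pi_{j_*,m}+2\sum_{j=j_*}^{m-1}\int_{\mathcal E_{j+1,m}}V_j\,d\mathfrak m .
\end{equation}

Let $Z$ be a base cell of the $j$-th ring, of level $n=\lfloor3j/4\rfloor$. A wave replaces $\omega_Z$ by $\omega_Z\oplus\one_B$, where $B$ is the set of corners of $Z$ in $W$. Nothing changes unless $W$ separates two corners of $Z$, whose effective resistance is $\lesssim R_n$. Moreover $J(\omega_Z,\one_B)=0$ unless $W$ separates the ends of one of the six edges at these corners. By \eqref{slow} and Lemma \ref{WaveTree}, the integral over $\mathcal E_{j+1,m}$ of the absolute change of $g_q(\omega_Z)$ is $\lesssim\beta_ne^{-0.473n}\,\overline\Pi_{j+1,m}$. Summing with the help of \eqref{energy}, we get
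$$\int_{\mathcal E_{j+1,m}}V_j\,d\mathfrak m\lesssim3^K(9/5)^{j/8}e^{-0.473\cdot3j/4}\;\overline\Pi_{j+1,m}\lesssim e^{-0.28j}\;\overline\Pi_{j+1,m}.$$
We now average \eqref{decomposition} and use Lemma \ref{Spine}. The result is
$$\lesssim(\lambda/3)^m\Big(1+\sum_je^{-0.28j}(3/\lambda)^j\Big),$$
and the series converges because $\log(3/\lambda)<0.272$.

\emph{Lower bound.} In a forest rooted at the corners of $\Gamma_N$, the \emph{past} of $o$ is the set of its descendants, including $o$. Deleting the parent edge of $o$ gives a forest with the extra root $o$, whose component is this past and misses a neighbour of $o$. The map is at most $4$-to-$1$. By Lemma \ref{Waves} and Proposition \ref{Burn}, the last wave contains a cell of level $m$ with probability at least a quarter of the probability that the past of $o$ does.

Let $m\leq N-2$. By the list in Section \ref{Gasket}, a given cell of level $m+1$ has, with probability at least $\kappa$, two children of type $T$ such that the root of the second is passive in the first. Every vertex on the path leading to this corner through the first child then has the second child in its past. By Lemma \ref{Trunk}, the expected number of such vertices in $\Gamma_N$ is $\gtrsim3^{N-m}\lambda^m$. So the last wave contains a cell of level $m$ with probability $\gtrsim(\lambda/3)^m$. Such a cell has at least $3^m$ vertices and diameter $2^m$.
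\end{proof}

\subsection{Criticality in the random weak limit}

Choose the positions of $C_0\subset C_1\subset\dots$ within their parents independently and uniformly, and let $o$ be a uniform corner of $C_0$. The rooted graph $(\Gamma,o)$, $\Gamma=\bigcup_NC_N$, is the random weak limit of the sequence $\{\Gamma_N\}$. It is recurrent and almost surely one-ended, so its uniform spanning tree is one-ended \cite{EH}. The stationary measures on the $C_N$ therefore converge weakly \cite{AJ,MN,JW}. Let $\PP_{\Gamma,o}$ be the law of the avalanche triggered at $o$ in the limit.

\begin{cor}\label{Limit}
For all $M\geq1$ we have $\EE\,\PP_{\Gamma,o}(|Av|\geq M)\asymp M^{-\gamma}$. For almost every $(\Gamma,o)$, the avalanche is almost surely finite and $\PP_{\Gamma,o}(|Av|\geq M)=O(M^{-\gamma}\log^2M)$ as $M\to\infty$.
\end{cor}

\begin{proof}
The event $|Av|\geq M$ depends on finitely many heights, so Theorem \ref{Main} passes to the limit. It follows that $\sum_mm^{-2}3^{\gamma m}\PP_{\Gamma,o}(|Av|\geq3^m)$ has finite expectation, which gives the second assertion.
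\end{proof}

\end{document}
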